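\documentclass[reqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Isomorphism and similarity]{Isomorphism and similarity for multiplier
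algebras on the Drury-Arveson space and for models of commuting row contractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every isomorphism between the multiplier algebras of two varieties
in the unit ball, in finite or infinite dimension, is induced by an invertible
weighted composition operator between the corresponding quotients of the
Drury-Arveson space. Thus algebraic isomorphism, completely bounded isomorphism
and similarity coincide for these algebras, and a complete Pick space is
determined up to a weight by its multipliers. More generally, every bounded
isomorphism between the commutants of two pure commuting row contractions of
defect one is a similarity. The main tool is an extension of Bourgain's
Grothendieck theorem for $H^\infty$ to the multiplier algebra of every complete
Pick space, with an absolute constant.
\end{abstract}

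\subjclass{47A13, 47A45, 46E22, 47L30, 46B28}
\keywords{Drury-Arveson space, complete Pick kernel, isomorphism problem,
operator model theory, Grothendieck's theorem}

\maketitle

\section{Introduction}\label{S:intro}

We write $\cL(\cE)$ for the algebra of bounded operators on a Hilbert space $\cE$
and $P_\cN$ for the orthogonal projection onto a subspace $\cN$. Let $H^2$ be the
Hardy space of the unit disk $\D$ and let $H^\infty$ be its multiplier algebra.
If $S$ is a nonconstant inner function or $S=0$, then
\[
K_S(z,\zeta)=\frac{1-S(z)\overline{S(\zeta)}}{1-z\overline\zeta}
\]
is the reproducing kernel of the space $\cH(K_S)=H^2\ominus SH^2$. The
compression $T_S$ of the shift to this space is the associated model operator. We
start from three classical results, due respectively to Sz.-Nagy and Foias
\cite{NF}, Sarason \cite{Sar} and Bourgain \cite{Bou}.

\begin{theorem}\label{T:disk}
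\begin{enumerate}
\item A contraction $T$ such that $T^{*n}\to0$ strongly and $I-TT^*$ has rank one
is unitarily equivalent to some $T_S$.
\item The commutant of $T_S$ consists of the compressions to $\cH(K_S)$ of
multiplications by $H^\infty$ functions.
\item There is a constant $C$ such that
\[
\sum_i\|u\varphi_i\|^2\le C\|u\|^2\sup_{z\in\D}\sum_i|\varphi_i(z)|^2
\]
for every bounded linear map $u$ from $H^\infty$ into a Hilbert space and all
$\varphi_1,\dots,\varphi_n\in H^\infty$. Moreover, the dual of $H^\infty$ has
cotype $2$.
\end{enumerate}
\end{theorem}

Our aim is to extend part (3) to the ball and to deduce that the algebra in part
(2) determines the model on which it acts.

\smallskip

Let $1\le d\le\infty$ and let $\B^d$ be the open unit ball of $\C^d$ (of $\ell^2$
if $d=\infty$). The Drury-Arveson space $\cH(k_d)$ has the reproducing kernel
\[
k_d(z,\zeta)=\frac1{1-\langle z,\zeta\rangle}.
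\]
For a nonempty set $X\subset\B^d$, let $\cH(X)$ be the space whose kernel is the
restriction of $k_d$ to $X\times X$, and let $\cM(X)$ be its multiplier algebra.
Up to a rescaling of the kernel, these are all the separable irreducible complete
Pick spaces \cite{AM}. We write $\|f\|$ for the Hilbert space norm, $M_\varphi$
for multiplication by $\varphi$, and $\|\varphi\|_\cM=\|M_\varphi\|$. For a finite
or infinite sequence $\varphi=(\varphi_j)$ of functions we put
\begin{equation}\label{1.1}
\|\varphi\|^2=\sum_j\|\varphi_j\|^2,\quad
\|\varphi\|_c^2=\Big\|\sum_jM_{\varphi_j}^*M_{\varphi_j}\Big\|,\quad
\|\varphi\|_r^2=\Big\|\sum_jM_{\varphi_j}M_{\varphi_j}^*\Big\|.
\end{equation}

\begin{definition}\label{D:model}
A {\em model space} is a nonzero closed subspace $\cN\subset\cH(k_d)$ which is
invariant under $M_\varphi^*$ for all $\varphi\in\cM(\B^d)$. We put
\[
\pi_\cN(\varphi)=P_\cN M_\varphi|_\cN,\qquad \cA(\cN)=\pi_\cN(\cM(\B^d)).
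\]
A {\em variety} is a nonempty set $\cV\subset\B^d$ which is the common zero set of
a family of functions in $\cH(k_d)$.
\end{definition}

The first two parts of Theorem \ref{T:disk} have the following known extensions.
See \cite{MV,Arv} for part (1) and \cite{BTV,DP} for part (2).

\begin{theorem}\label{T:ball}
Let $\cN$ be a model space, let $T_j=\pi_\cN(z_j)$ and let $\bT=(T_j)$.
\begin{enumerate}
\item $\bT$ is a pure commuting row contraction of defect one, that is,
$I-\sum T_jT_j^*$ has rank one. Every such tuple is unitarily equivalent to one
obtained in this way.
\item $\cA(\cN)$ is the commutant of $\bT$, and each $a\in\cA(\cN)$ equals
$\pi_\cN(\varphi)$ for some $\varphi$ with $\|\varphi\|_\cM=\|a\|$.
\end{enumerate}
\end{theorem}

Model spaces are the de Branges-Rovnyak spaces $\cH(K_S)$ of inner row multipliers
$S$ \cite{MT}, and $\bT^*$ is the state-space tuple of a canonical realization of
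$S$. Bhattacharyya, Eschmeier and Sarkar \cite{BES} classified pure commuting row
contractions up to unitary equivalence by their characteristic functions. Ball and
Bolotnikov \cite{BB} developed canonical models and unitary invariants for larger
classes of tuples. Much less is known if one allows similarities and changes of
variables. The natural invariant is then the algebra $\cA(\cN)$, and the question
is whether this invariant is complete.

If $\cN$ is spanned by the kernel functions at the points of a variety $\cV$, then
$\cN$ and $\cA(\cN)$ are identified with $\cH(\cV)$ and $\cM(\cV)$. We arrive at
the {\em isomorphism problem} of Davidson, Ramsey and Shalit \cite{DRS1,DRS2}:
when are $\cM(\cV)$ and $\cM(\cV')$ isomorphic? They showed that complete
isometries come from automorphisms of the ball. They also showed that, in finite
dimension, an algebraic isomorphism is a composition operator if the varieties are
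finite unions of irreducible and discrete ones. Biholomorphic equivalence, even by
multipliers, does not imply isomorphism \cite{DRS2,DHS}. The problem has been
solved for homogeneous varieties \cite{DRS1,H1}, for unitarily invariant kernels
\cite{H2}, and for regular embeddings of disks and finite Riemann surfaces
\cite{APV,KMS,DHS}. Quantitative results for finite sets are in \cite{OPS}, and
\cite{SS,HS} are surveys. To our knowledge it was not known in general whether an
isomorphism must be completely bounded, or whether it must be a similarity. We
prove both statements, with no restriction on the varieties or the dimensions.

\begin{theorem}\label{T:A}
Let $\cN\subset\cH(k_d)$ and $\cN'\subset\cH(k_{d'})$ be model spaces, where
$1\le d,d'\le\infty$. Let $\Lambda\colon\cA(\cN)\to\cA(\cN')$ be a bounded algebra
isomorphism. Then there is an invertible operator $L\colon\cN\to\cN'$ such that
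\[
\Lambda(a)=LaL^{-1}\quad(a\in\cA(\cN)),\qquad
\|L\|\le C\|\Lambda\|^2,\qquad \|L^{-1}\|\le C\|\Lambda^{-1}\|^2,
\]
where $C$ is an absolute constant.
\end{theorem}

For two kernels we write $k\preceq k'$ if $k'-k$ is a positive kernel.

\begin{theorem}\label{T:B}
Let $\cV\subset\B^d$ and $\cV'\subset\B^{d'}$ be varieties, $1\le d,d'\le\infty$.
Every algebra isomorphism $\Lambda\colon\cM(\cV)\to\cM(\cV')$ has the form
$\Lambda\varphi=\varphi\circ\tau$ for a bijection $\tau\colon\cV'\to\cV$. Moreover,
there is a zero-free function $\omega$ on $\cV'$ such that
$f\mapsto\omega\cdot(f\circ\tau)$ is an invertible operator from $\cH(\cV)$ onto
$\cH(\cV')$. The following are equivalent:
\begin{enumerate}
\item $\cM(\cV)$ and $\cM(\cV')$ are isomorphic as algebras.
\item $\cM(\cV)$ and $\cM(\cV')$ are completely boundedly isomorphic.
\item $\cM(\cV)$ and $\cM(\cV')$ are similar.
\item There are a bijection $\tau\colon\cV'\to\cV$, a function $\omega$ and a
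constant $c\ge1$ such that, on $\cV'\times\cV'$,
\begin{equation}\label{1.2}
\frac{c^{-1}}{1-\langle z,\zeta\rangle}\preceq
\frac{\omega(z)\overline{\omega(\zeta)}}{1-\langle\tau(z),\tau(\zeta)\rangle}
\preceq\frac{c}{1-\langle z,\zeta\rangle}.
\end{equation}
\end{enumerate}
\end{theorem}

These theorems cannot follow from an automatic complete boundedness of
homomorphisms, since by Pisier's example \cite{Pis} that already fails for $d=1$.
As in Haagerup's work on cyclic representations of $C^*$-algebras \cite{Haa}, we
use a Grothendieck inequality instead. The one we need is the following extension
of Theorem \ref{T:disk}(3). The symbol $\E$ denotes the average over
$\eps\in\{-1,1\}^n$, and throughout the paper $c_0=10^6$. We have not tried to
optimize constants.

\begin{theorem}\label{T:C}
Let $0\in X\subset\B^d$, $1\le d\le\infty$, and let
$\varphi=(\varphi_1,\dots,\varphi_n)$ be multipliers of $\cH(X)$.
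\begin{enumerate}
\item There are multipliers $\Psi_\eps$, $\eps\in\{-1,1\}^n$, such that
\[
\|\Psi_\eps\|_\cM\le c_0\|\varphi\|_c\quad\text{for all }\eps,\qquad
\E[\eps_i\Psi_\eps]=\varphi_i\quad(i=1,\dots,n).
\]
\item Every bounded linear map $u$ from $\cM(X)$ into a Hilbert space satisfies
\[
\sum_i\|u\varphi_i\|^2\le c_0^2\|u\|^2\|\varphi\|_c^2 .
\]
\item The dual of $\cM(X)$ has cotype $2$.
\end{enumerate}
\end{theorem}

Section \ref{S:acc} collects three operator inequalities. Section \ref{S:maj}
contains the main construction, that of accretive majorants. Theorem \ref{T:C} is
proved in Section \ref{S:GT}, Theorem \ref{T:A} in Section \ref{S:sim}, and Theorem
\ref{T:B} in Section \ref{S:var}.

\smallskip

It may help to see the construction first in the disk. Given a unit vector
$\xi\in H^2$, let $W$ be the analytic function with real part $1+|\xi|^{4/3}$ on
the circle. By the theorem of M. Riesz, $F=W^{3/4}$ lies in $H^2$. It dominates
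$\xi$ and takes values in an acute sector. For two such functions the quotient
$F/(F+G)$ is bounded, and it serves as an analytic cut-off. Majorants and cut-offs
of this kind underlie Bourgain's proof and Kislyakov's versions of it \cite{Kis}.
In the Drury-Arveson space the norm of $\xi$ is not determined by $|\xi|$, and
$|\xi|^{4/3}$ has no meaning. The only available substitute for a modulus is the
Sarason function $V_\xi$ of \cite{AHMR}, whose real part plays the role of
$|\xi|^2$. We therefore obtain $W$ by solving the nonlinear equation
\begin{equation}\label{1.3}
W=1+V_{\xi W^{-1/4}},
\end{equation}
and we use Kato's inequality for fractional powers in place of the theorem of
M. Riesz. Majorants without the sector condition are provided by the factorization
theorem of Jury and Martin \cite{JM}. For our arguments the sector condition is
essential.

\section{Accretive functions}\label{S:acc}

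In Sections \ref{S:acc}--\ref{S:GT} we fix a set $X\subset\B^d$ containing $0$. The
letter $Y$ always denotes a finite subset of $X$ containing $0$. The constant $1$
is the kernel function at the origin and is a unit vector. The algebra $\cM(X)$
contains the polynomials and so is dense in $\cH(X)$. Products of a sequence with
a function are taken termwise. We use two known facts.

\smallskip

(P) {\em Every function on $Y$ extends to an element of $\cM(X)$ with the same
multiplier norm.} This is the Pick property, a special case of Theorem
\ref{T:ball}(2).

\smallskip

(H) {\em $\|\varphi\|_r\le\|\varphi\|_c$ for every sequence of multipliers of
$\cH(X)$.} This is Hartz's column-row theorem \cite{H3}.

\begin{definition}
A function $W$ on $X$ is {\em accretive} if
$(W(z)+\overline{W(\zeta)})k_d(z,\zeta)$ is a positive kernel. It is {\em strictly
accretive} if $W-c$ is accretive for some $c>0$.
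\end{definition}

If $X$ is finite, then $\cH(X)$ and $\cM(X)$ consist of all functions on $X$, and
$W$ is accretive exactly when $\re M_W\ge0$. In general, accretivity and upper
bounds on $\|\cdot\|$, $\|\cdot\|_\cM$ and $\|\cdot\|_c$ are positivity conditions
on kernels. So they hold on $X$ if and only if they hold on every $Y$, and they
are preserved by pointwise limits. This gives a {\em compactness principle}: if
functions $f_Y$ on $Y$ satisfy such conditions uniformly in $Y$ and are bounded at
each point, then a subnet converges pointwise to a function on $X$ satisfying the
same conditions.

We use von Neumann's inequality in the following form. Let $A$ be a matrix with
$\re A\ge cI$, $c>0$, and let $f$ be holomorphic near the half-plane
$\Pi_c=\{\re w\ge c\}$. Then
\begin{equation}\label{2.1}
\|f(A)\|\le\sup_{\Pi_c}|f|,\qquad\text{and}\qquad
\re f(A)\ge0\ \text{ if }\ \re f\ge0\text{ on }\Pi_c.
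\end{equation}
By Sz.-Nagy's dilation theorem, the norm bound also holds for row- and
column-valued $f$. Restricting to finite sets, we see that
$\|f\circ W\|_\cM\le\sup_{\Pi_c}|f|$ whenever $W-c$ is accretive, and that
$f\circ W$ is accretive if $\re f\ge0$ on $\Pi_c$. Powers always refer to the
principal branch.

The first lemma is from \cite{AHMR}. We include a short proof.

\begin{lemma}\label{L:sar}
Let $X$ be finite and let $g=(g_j)$ satisfy $\|g\|<\infty$. Put
\[
Q=\sum_jM_{g_j}^*M_{g_j},\qquad V_g=2Q1-\|g\|^2\in\cH(X).
\]
Then $Q\le\re M_{V_g}$, $V_g(0)=\|g\|^2$, and
\begin{equation}\label{2.2}
\langle V_g,f\rangle=2\sum_j\langle g_j,g_jf\rangle-\|g\|^2\overline{f(0)}
\qquad(f\in\cH(X)).
\end{equation}
\end{lemma}

\begin{proof}
Formula \eqref{2.2} is immediate, and $f=1$ gives the value of $V_g(0)$. Let $P$ be
the projection onto the constants. Let $Z$ be the row operator with entries
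$M_{z_i}$, and let $\Gamma(A)=\sum_iM_{z_i}AM_{z_i}^*$. Testing on kernel functions
shows that $ZZ^*=\Gamma(I)=I-P$ and that $\Gamma^n(A)\to0$ for every $A$.

Since $Z$ is a contraction and multiplication operators commute, we have
$Z^*QZ\le Q\otimes I$. Hence
\[
(I-P)Q(I-P)=Z(Z^*QZ)Z^*\le\Gamma(Q).
\]
On the other hand, $M_{V_g}-\Gamma(M_{V_g})=M_{V_g}P=2QP-PQP$. Taking real parts
gives
\[
\re M_{V_g}-\Gamma(\re M_{V_g})=Q-(I-P)Q(I-P)\ge Q-\Gamma(Q).
\]
Thus $D=\re M_{V_g}-Q$ satisfies $D\ge\Gamma(D)\ge\Gamma^2(D)\ge\cdots\to0$.
\end{proof}

The next lemma and its proof are essentially those of Kato \cite{Kato}.

\begin{lemma}\label{L:kato}
Let $A$ be a matrix with $\re A>0$ and let $0<s<\frac12$. Put
$\kappa_s=\tan(\frac\pi4+\frac{\pi s}2)$. Then $U=(A^*)^sA^{-s}$ satisfies
$\|U\|\le\kappa_s$ and $\re U\ge\kappa_s^{-1}I$.
\end{lemma}

\begin{proof}
The function $U(\lambda)=(A^*)^\lambda A^{-\lambda}$ is entire and $U(0)=I$. If
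$y=A^\lambda x$, then
$\langle U(\lambda)y,y\rangle=\langle x,A^{2\re\lambda}x\rangle$. By \eqref{2.1},
$\re U(\lambda)\ge0$ in the strip $|\re\lambda|<\frac12$. So
$B(\lambda)=(U(\lambda)-I)(U(\lambda)+I)^{-1}$ is holomorphic and contractive there,
and $B(0)=0$.

The function $\tan(\pi\lambda/2)$ maps the strip conformally onto $\D$. The Schwarz
lemma therefore gives $\|B\|\le r:=\tan(\pi s/2)$ for $B=B(s)$. Now
\[
U=(I+B)(I-B)^{-1},\qquad \re U=(I-B^*)^{-1}(I-B^*B)(I-B)^{-1}.
\]
Both estimates follow, because $\kappa_s=(1+r)/(1-r)$.
\end{proof}

For a general matrix $A$ with $\re A>0$ there is no universal bound for
$(\re A)^{1/2}A^{-1/2}$. The following lemma gains such a bound from commutativity.
The proof is a square function argument of the type used in \cite{KW}.

\begin{lemma}\label{L:sqrt}
Let $X$ be finite and let $W$ be strictly accretive. If
$\sum_jM_{g_j}^*M_{g_j}\le\re M_W$, then $\|gW^{-1/2}\|_c\le\pi/\sqrt2$.
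\end{lemma}

\begin{proof}
For $t>0$ and $x\in\cH(X)$ we have
\[
4t\|gx\|^2\le4t\re\langle Wx,x\rangle=\|(W+t)x\|^2-\|(W-t)x\|^2\le\|(W+t)x\|^2 .
\]
So the sequence $m_t=\sqrt t\,g/(W+t)$ satisfies $\|m_t\|_c\le\frac12$.

Put $\psi_t(w)=t^{-1/4}w^{1/4}(w+t)^{-1/2}$. If $\re w>0$, then
$|w+t|\ge(|w|+t)/\sqrt2$, and hence
\[
\int_0^\infty|\psi_t(w)|^2\,dt\le\sqrt2\,\pi,\qquad
\int_0^\infty\psi_t(w)^2\frac{\sqrt t}{w+t}\,dt=w^{-1/2}.
\]
Let $A_t=\psi_t(M_W)$. The column and row forms of \eqref{2.1} show that
\[
\int_0^\infty\|A_tx\|^2\,dt\le\sqrt2\,\pi\|x\|^2,\qquad
\int_0^\infty\|A_t^*x\|^2\,dt\le\sqrt2\,\pi\|x\|^2 .
\]
For a sequence $y=(y_j)$ with $\|y\|<\infty$, commutativity gives
\[
\sum_j\langle g_jW^{-1/2}x,y_j\rangle
=\int_0^\infty\sum_j\langle m_{t,j}A_tx,A_t^*y_j\rangle\,dt .
\]
By the Cauchy-Schwarz inequality, the modulus of the right side is at most
$\frac12\sqrt2\,\pi\|x\|\|y\|$.
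\end{proof}

\section{Accretive majorants}\label{S:maj}

\begin{definition}\label{D:F}
We denote by $\cF(X)$ the set of functions $F=W^{3/4}$ on $X$ such that $W-1$ is
accretive and $\|F\|\le4$.
\end{definition}

The set $\cF(X)$ contains $1$ and is compact in the topology of pointwise
convergence. By \eqref{2.1}, every $F\in\cF(X)$ is strictly accretive and satisfies
$\|1/F\|_\cM\le1$.

\begin{theorem}\label{T:maj}
For every sequence $\xi=(\xi_j)$ in $\cH(X)$ with $\|\xi\|\le1$ there is
$F\in\cF(X)$ such that $\|\xi/F\|_c\le3$.
\end{theorem}

\begin{proof}
By the compactness principle we may assume that $X$ is finite. The proof has three
steps.

\medskip

{\bf Step 1:} {\em Equation \eqref{1.3} has a solution $W$ with $W-1$ accretive.}

\smallskip

Let ${\mathcal C}$ be the closed convex set of all $W$ such that $W-1$ is accretive.
For $W\in{\mathcal C}$ we have $\|W^{-1/4}\|_\cM\le1$ by \eqref{2.1}, and so
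$\|\xi W^{-1/4}\|\le1$. By Lemma \ref{L:sar}, the continuous map
$W\mapsto1+V_{\xi W^{-1/4}}$ sends ${\mathcal C}$ into ${\mathcal C}$. Its range is
bounded because $\cH(X)$ is finite-dimensional. Brouwer's theorem, applied to the
closed convex hull of the range, gives a fixed point $W$. We put
\[
g=\xi W^{-1/4},\qquad F=W^{3/4}.
\]

{\bf Step 2:} {\em $\|\xi/F\|_c\le3$.}

\smallskip

By Lemma \ref{L:sar}, $\sum_jM_{g_j}^*M_{g_j}\le\re M_{V_g}\le\re M_W$. Since
$\xi/F=gW^{-1/2}$, Lemma \ref{L:sqrt} gives $\|\xi/F\|_c\le\pi/\sqrt2<3$.

\medskip

{\bf Step 3:} {\em $\|F\|\le4$.}

\smallskip

Let $U=(M_W^*)^{1/4}M_W^{-1/4}$ and $\kappa=\kappa_{1/4}=1+\sqrt2$. We compute the
inner product $\langle W,W^{1/2}\rangle$ in two ways. First,
\[
\langle W,W^{1/2}\rangle=\langle M_W^{1/4}F,M_W^{-1/4}F\rangle=\langle F,UF\rangle .
\]
Second, we use $W=1+V_g$, the value $W(0)=1+\|g\|^2$, and \eqref{2.2}:
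\begin{align*}
\langle W,W^{1/2}\rangle
&=(1-\|g\|^2)(1+\|g\|^2)^{1/2}+2\sum_j\langle W^{-1/4}\xi_j,W^{1/4}\xi_j\rangle\\
&=(1-\|g\|^2)(1+\|g\|^2)^{1/2}+2\sum_j\langle U\xi_j,\xi_j\rangle .
\end{align*}
The first term on the right is at most $1$. Taking real parts and applying both
estimates of Lemma \ref{L:kato}, we get $\kappa^{-1}\|F\|^2\le1+2\kappa$. Thus
$\|F\|^2\le\kappa(1+2\kappa)<16$.
\end{proof}

The sector condition prevents cancellation in sums of majorants. The next
proposition makes this precise.

\begin{proposition}\label{P:part}
Let $(F_n)$ be a finite or infinite sequence in $\cF(X)$, and let $(t_n)$ be a
summable sequence of positive numbers. Put $F=\sum_nt_nF_n$. Then $F$ belongs to
$\cH(X)$ and is strictly accretive, so that $1/F\in\cM(X)$. The functions
$v_n=(t_nF_n)^{1/2}F^{-1/2}$ satisfy
\[
v_n^2F=t_nF_n,\qquad \|(v_n)\|_c\le5 .
\]
\end{proposition}

\begin{proof}
Only the last estimate needs proof, and we may assume that $X$ is finite. Write
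$F_n=W_n^{3/4}$. Let $R_n$ be multiplication by $t_n^{1/2}W_n^{3/8}$, and let
$U_n=(M_{W_n}^*)^{3/8}M_{W_n}^{-3/8}$. Then $R_n^*=U_nR_n$. By Lemma \ref{L:kato},
\[
\re\langle t_nF_nx,x\rangle=\re\langle R_nx,R_n^*x\rangle
=\re\langle R_nx,U_nR_nx\rangle\ge\kappa_{3/8}^{-1}\|R_nx\|^2 .
\]
Hence $\sum_nR_n^*R_n\le\kappa_{3/8}\re M_F$. Lemma \ref{L:sqrt}, with $F$ in the
role of $W$, gives $\|(v_n)\|_c\le\kappa_{3/8}^{1/2}\pi/\sqrt2$. This is less than
$5$, since $\kappa_{3/8}=\tan(7\pi/16)<5.03$.
\end{proof}

We can now cut off a multiplier while controlling the error on a prescribed vector
$\xi$. It is important that $F$ below does not depend on $\Phi$.

\begin{proposition}\label{P:cut}
Let $\xi$ and $F$ be as in Theorem \ref{T:maj}. For every $\Phi\in\cM(X)$ and every
$t>0$ there is $h\in\cM(X)$ such that
\[
\|\Phi h\|_\cM\le75\,t,\qquad \|(1-h)\xi\|\le300\,t^{-1}\|\Phi F\| .
\]
\end{proposition}

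\begin{proof}
If $\Phi=0$, take $h=1$. Otherwise, Theorem \ref{T:maj} provides $G\in\cF(X)$ with
$\|\Phi F/G\|_\cM\le3\|\Phi F\|$. Put
\[
s=t^{-1}\|\Phi F\|,\qquad h=\frac F{F+sG}.
\]
Proposition \ref{P:part}, applied to the sum $F+sG$, shows that $\|h\|_\cM\le25$
and $\|1-h\|_\cM\le25$. The required estimates follow from the identities
\[
\Phi h=\frac{\Phi F}{sG}\,(1-h),\qquad (1-h)\xi=\frac\xi F\cdot h\cdot sG
\]
and the bound $\|G\|\le4$.
\end{proof}

\section{Operators from multiplier algebras into Hilbert space}\label{S:GT}

We first solve the problem in Theorem \ref{T:C}(1) approximately and then iterate.
This scheme is the one used by Haagerup and Musat \cite{HM} for noncommutative
Khintchine inequalities. Proposition \ref{P:cut} replaces their spectral
truncation.

\begin{lemma}\label{L:half}
Let $X$ be finite and let $\varphi=(\varphi_1,\dots,\varphi_n)$ satisfy
$\|\varphi\|_c\le1$. There are functions $\Psi_\eps$ with
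$\|\Psi_\eps\|_\cM\le c_0/2$ such that the remainders
$r_i=\varphi_i-\E[\eps_i\Psi_\eps]$ satisfy $\|(r_i)\|_c\le\frac12$.
\end{lemma}

\begin{proof}
Let $\rho$ be a state on $\cL(\cH(X))$. It has the form
$\rho(A)=\sum_j\langle A\xi_j,\xi_j\rangle$ with $\|\xi\|=1$. Choose $F$ for $\xi$
by Theorem \ref{T:maj}. Put $\Phi_\eps=\sum_i\eps_i\varphi_i$, and let $h_\eps$ be
the function given by Proposition \ref{P:cut} for $\Phi=\Phi_\eps$ and $t=6000$.
Then $\Psi_\eps=\Phi_\eps h_\eps$ satisfies $\|\Psi_\eps\|_\cM\le c_0/2$. Since
$\E\|\Phi_\eps F\|^2=\sum_i\|\varphi_iF\|^2\le16$, we also have
\begin{equation}\label{4.1}
\E\|(1-h_\eps)\xi\|^2\le\frac1{25}.
\end{equation}
The remainders are
\[
r_i=\E[\eps_i\Phi_\eps(1-h_\eps)]=\varphi_ia+\sum_{j\ne i}\varphi_ja_{ij},
\]
where $a=\E[1-h_\eps]$ and $a_{ij}=\E[\eps_i\eps_j(1-h_\eps)]$. The functions $1$ and
$\eps_i\eps_j$ $(i<j)$ are orthonormal. So \eqref{4.1} and Bessel's inequality give
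$\|a\xi\|\le\frac15$ and $\sum_{i\ne j}\|a_{ij}\xi\|^2\le\frac2{25}$. Using (H), we
obtain
\[
\Big(\sum_i\|r_i\xi\|^2\Big)^{1/2}
\le\|\varphi\|_c\|a\xi\|+\|\varphi\|_r\Big(\sum_{i\ne j}\|a_{ij}\xi\|^2\Big)^{1/2}
\le\frac{1+\sqrt2}5<\frac12 .
\]

Thus for each state $\rho$ there is a family $(\Psi_\eps)$, bounded by $c_0/2$, for
which $\sum_i\rho(M_{r_i}^*M_{r_i})\le\frac14$. This expression is continuous, convex
in $(\Psi_\eps)$ and affine in $\rho$, and both variables range over compact convex
sets. By the minimax theorem, one family works for all states.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:C}]
Suppose first that $X$ is finite. Apply Lemma \ref{L:half} to $\varphi$, then to the
remainder, and so on, rescaling each time. The family obtained at step
$m=0,1,\dots$ is bounded by $2^{-m-1}c_0\|\varphi\|_c$, and the remainders tend to
$0$. The sum of these families satisfies (1). For general $X$, part (1) follows by
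the compactness principle.

By (1) we have $u\varphi_i=\E[\eps_i\,u\Psi_\eps]$. Bessel's inequality gives
$\sum_i\|u\varphi_i\|^2\le\E\|u\Psi_\eps\|^2$, which proves (2).

Finally, let $\ell_1,\dots,\ell_n$ be bounded functionals on $\cM(X)$. By (1),
\[
\Big|\sum_i\ell_i(\varphi_i)\Big|=\Big|\E\sum_i\eps_i\ell_i(\Psi_\eps)\Big|
\le c_0\Big(\sum_i\|\varphi_i\|_\cM^2\Big)^{1/2}\,\E\Big\|\sum_i\eps_i\ell_i\Big\| .
\]
Taking the supremum over $\varphi$ gives
$(\sum_i\|\ell_i\|^2)^{1/2}\le c_0\,\E\|\sum_i\eps_i\ell_i\|$. This is (3).
\end{proof}

\begin{corollary}\label{C:row}
Let $\alpha\colon\cM(X)\to\cL(\cE)$ be a bounded linear map and let $(v_n)$ be a
sequence of multipliers. Then
\[
\sum_n\|\alpha(v_n)^*y\|^2\le c_0^2\|\alpha\|^2\|(v_n)\|_c^2\,\|y\|^2\qquad(y\in\cE).
\]
\end{corollary}

\begin{proof}
The map $\varphi\mapsto\alpha(\varphi)^*y$ is linear with values in the conjugate
Hilbert space of $\cE$. Apply Theorem \ref{T:C}(2) to the finite subfamilies of
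$(v_n)$.
\end{proof}

\begin{definition}
A bounded linear map $u$ from $\cM(X)$ into a Hilbert space is {\em normal} if it
takes bounded, pointwise convergent nets to weakly convergent nets with the
corresponding limit.
\end{definition}

In other words, $u$ is weak-$*$ continuous. We now have what is needed for the
factorization form of Theorem \ref{T:C}.

\begin{theorem}\label{T:fact}
Let $u\colon\cM(X)\to\cE$ be normal. Then there are $F\in\cF(X)$ and an operator
$R\colon\cH(X)\to\cE$ such that
\[
\|R\|\le3c_0\|u\|,\qquad u\varphi=R(\varphi F)\quad\text{for all }\varphi\in\cM(X).
\]
\end{theorem}

\begin{proof}
{\bf Step 1:} {\em If a bounded linear map $u_0\colon\cM(X)\to\cE$ annihilates the
ideal $J_Y$ of multipliers vanishing on some $Y$, then there is $F\in\cF(X)$ such
that $\|u_0\varphi\|\le3c_0\|u_0\|\,\|\varphi F\|$ for all $\varphi$.}

\smallskip

This is Pietsch's domination argument. By (P) we may regard $u_0$ as a map on
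$\cM(Y)$ with the same norm. The operators
\[
c_0^2\|u_0\|^2\sum_iM_{\varphi_i}^*M_{\varphi_i}-\Big(\sum_i\|u_0\varphi_i\|^2\Big)I
\]
on $\cH(Y)$ form a convex cone. By Theorem \ref{T:C}(2), none of them is negative
definite. Separating this cone from the open cone of negative definite operators,
we find a state which is nonnegative on it. That is, there is a sequence $\xi$ in
$\cH(Y)$ with $\|\xi\|=1$ and
\[
\|u_0\varphi\|\le c_0\|u_0\|\,\|\varphi\xi\| .
\]
Extend each $\xi_j$ to $X$ without changing its norm. Restriction is contractive,
so the inequality remains valid with the norm of $\cH(X)$. If $F$ is given by
Theorem \ref{T:maj}, then $\|\varphi\xi\|\le3\|\varphi F\|$.

\medskip

{\bf Step 2:} {\em There is $F\in\cF(X)$ such that}
\begin{equation}\label{4.2}
\|u(\psi/F)\|\le3c_0\|u\|\,\|\psi\|\qquad(\psi\in\cM(X)).
\end{equation}

Let $\ell$ be a normal functional and let $\delta>0$. Continuity at $0$ on the unit
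ball gives a set $Y$ such that $\|\ell|_{J_Y}\|\le\delta$. Subtracting a Hahn-Banach
extension of $\ell|_{J_Y}$, we approximate $\ell$ within $\delta$ by a functional
annihilating $J_Y$.

Now let $P$ be a finite-rank projection on $\cE$. Applying this to each coordinate
of $Pu$, we find $u_0$ as in Step 1 with $\|Pu-u_0\|\le\delta$. So there is
$F_{P,\delta}\in\cF(X)$ such that
\[
\|Pu(\psi/F_{P,\delta})\|\le3c_0(\|u\|+\delta)\|\psi\|+\delta\|\psi\|_\cM
\qquad(\psi\in\cM(X)).
\]
Let $P$ increase to $I$ and let $\delta$ decrease to $0$. Along a subnet,
$F_{P,\delta}$ converges pointwise to some $F\in\cF(X)$. The multipliers
$\psi/F_{P,\delta}$ are then bounded and converge pointwise to $\psi/F$. By
normality, $\|P_0u(\psi/F)\|\le3c_0\|u\|\|\psi\|$ for each finite-rank projection
$P_0$. This gives \eqref{4.2}.

\medskip

{\bf Step 3:} {\em The operator $R$.}

\smallskip

By \eqref{4.2}, the map $\psi\mapsto u(\psi/F)$ extends to an operator $R$ on
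$\cH(X)$ with the stated bound. Write $F=W^{3/4}$ and put
\begin{equation}\label{4.3}
h_t=\frac t{t+W}\qquad(t>0).
\end{equation}
By \eqref{2.1}, $\|h_t\|_\cM\le1$, and both $Fh_t$ and $Wh_t$ are multipliers. Also
$h_t\to1$ pointwise as $t\to\infty$, so $h_tf\to f$ weakly for each $f\in\cH(X)$.
Letting $t\to\infty$ in the identity $R(\varphi Fh_t)=u(\varphi h_t)$, we obtain
$R(\varphi F)=u\varphi$.
\end{proof}

\section{Commutants of models: isomorphism and similarity}\label{S:sim}

Throughout this section, $\cN$, $\cN'$ and $\Lambda$ are as in Theorem \ref{T:A}.
The inverse of $\Lambda$ is bounded by the open mapping theorem. We abbreviate
\[
\cH=\cH(k_d),\qquad\cM=\cM(\B^d),\qquad\cF=\cF(\B^d),\qquad\pi=\pi_\cN,
\]
and use primes for the corresponding objects in $d'$ variables. Note that $\pi$ is
a homomorphism and that $P_\cN M_\varphi=\pi(\varphi)P_\cN$. Consider the unital
homomorphisms
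\[
\alpha=\Lambda\circ\pi\colon\cM\to\cL(\cN'),\qquad
\beta=\Lambda^{-1}\circ\pi'\colon\cM'\to\cL(\cN).
\]
They satisfy $\|\alpha\|\le\|\Lambda\|$ and $\|\beta\|\le\|\Lambda^{-1}\|$. The next
two lemmas are stated for $\alpha$. By symmetry they also hold for $\beta$.

We first show that weak-$*$ continuity is automatic. For isometric isomorphisms
such a conclusion follows from the uniqueness of the predual \cite{KY}. The function
$1-1/W$ below plays the role of the peak function of Amar and Lederer \cite{AL}.

\begin{lemma}\label{L:normal}
For each $\eta\in\cN'$, the map $\varphi\mapsto\alpha(\varphi)\eta$ is normal.
\end{lemma}

\begin{proof}
{\bf Step 1:} {\em If $W-1$ is accretive on $\B^d$, then $\alpha(1/W)$ has dense
range.}

\smallskip

With $h_t$ as in \eqref{4.3}, the range of $M_{1/W}$ contains $h_tf$ for all
$f\in\cH$ and $t>0$. So $M_{1/W}$ has dense range, and hence so does $\pi(1/W)$.

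By \eqref{2.1} we have $\|1-1/W\|_\cM\le1$. Thus $B=\alpha(1-1/W)$ is power bounded.
By the mean ergodic theorem, its Ces\`aro means converge strongly to an idempotent
$e$. This idempotent satisfies $e\,\alpha(1/W)=0$, and its kernel is the closure of
the range of $\alpha(1/W)$. The algebra $\cA(\cN')$ is a commutant by Theorem
\ref{T:ball}(2), so it contains $e$. Therefore $\Lambda^{-1}(e)\pi(1/W)=0$. Since
$\pi(1/W)$ has dense range, $e=0$.

\medskip

{\bf Step 2:} {\em If $(\varphi_n)$ is bounded in $\cM$ and $\|\varphi_n\|\to0$, then
$\alpha(\varphi_n)\to0$ strongly.}

\smallskip

It is enough to show that every subsequence has a further subsequence with this
property. So we may assume that $\sum_nn^2\|\varphi_n\|^2\le1$. Let $F=W^{3/4}$ be
given by Theorem \ref{T:maj} for $\xi=(n\varphi_n)$. Then
$\|\varphi_n/W\|_\cM\le3/n$, and so $\alpha(\varphi_n)\alpha(1/W)\to0$ in norm. The
operators $\alpha(\varphi_n)$ are uniformly bounded, and the claim follows from
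Step 1.

\medskip

{\bf Step 3:} {\em Passage to pointwise convergence.}

\smallskip

Let $\ell(\varphi)=\langle\alpha(\varphi)\eta,\eta'\rangle$ with $\eta'\in\cN'$. The
closed unit ball ${\mathcal B}$ of $\cM$ is a closed bounded subset of $\cH$. By
Step 2, $\ell$ is continuous on ${\mathcal B}$ for the norm of $\cH$. Hence the
convex sets
\[
\{\varphi\in{\mathcal B}:\re(\lambda\ell(\varphi))\ge c\}
\qquad(\lambda\in\C,\ c\in{\mathbb R})
\]
are norm closed in $\cH$, and therefore weakly closed. On ${\mathcal B}$, weak
convergence in $\cH$ is the same as pointwise convergence. Thus $\ell$ is
continuous on ${\mathcal B}$ for pointwise convergence.
\end{proof}

\begin{lemma}\label{L:int}
For each $\eta\in\cN'$ there are $F\in\cF$ and an operator $R\colon\cH\to\cN'$ such
that $RF=\eta$, $\|R\|\le3c_0\|\Lambda\|\|\eta\|$, and
\begin{equation}\label{5.1}
R=RP_\cN,\qquad RM_\varphi=\alpha(\varphi)R\quad(\varphi\in\cM).
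\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{L:normal} and Theorem \ref{T:fact} provide $F$ and $R$ with the stated
bound and with $R(\varphi F)=\alpha(\varphi)\eta$. In particular $RF=\eta$. The second
relation in \eqref{5.1} holds on $\cM F$. This space contains $\cM$ and so is dense
in $\cH$.

To prove the first relation, let $f\in\cN^\perp$. By Theorem \ref{T:maj} we can write
$f=\varphi G$ with $\varphi\in\cM$ and $G\in\cF$. The subspace $\cN^\perp$ is
invariant under multipliers, and $1/G\in\cM$, so $\varphi\in\cN^\perp$. It follows
that $\varphi\cH\subset\cN^\perp$, that is, $\pi(\varphi)=0$. Hence
$Rf=\alpha(\varphi)RG=0$.
\end{proof}

Lemma \ref{L:int} gives many intertwining operators in both directions. To combine
them into an invertible one we use a version of Rubio de Francia's iteration
\cite{RdF}.

\begin{proof}[Proof of Theorem \ref{T:A}]
{\bf Step 1:} {\em Two interlaced sequences of majorants.}

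\smallskip

Put $F_0=1$. Given $F_n\in\cF$, apply Lemma \ref{L:int} for $\beta$ to the vector
$P_\cN F_n$. This gives $G_n\in\cF'$ and $R_n'\colon\cH'\to\cN$. Then apply the lemma
for $\alpha$ to the vector $P_{\cN'}G_n$. This gives $F_{n+1}\in\cF$ and
$R_n\colon\cH\to\cN'$. For all $n\ge0$ we have
\begin{equation}\label{5.2}
R_n'G_n=P_\cN F_n,\qquad R_nF_{n+1}=P_{\cN'}G_n .
\end{equation}
Since $\|F_n\|\le4$ and $\|G_n\|\le4$, we also have
\[
\|R_n\|\le12c_0\|\Lambda\|,\qquad\|R_n'\|\le12c_0\|\Lambda^{-1}\| .
\]
Put
\[
F=\sum_{n\ge0}2^{-n}F_n,\qquad G=\sum_{n\ge0}2^{-n}G_n .
\]
By Proposition \ref{P:part}, $1/F\in\cM$ and $1/G\in\cM'$. So $P_\cN F$ is cyclic
for $\cA(\cN)$ and $P_{\cN'}G$ is cyclic for $\cA(\cN')$. The same proposition
provides sequences $(v_n)$ in $\cM$ and $(v_n')$ in $\cM'$, with column norms at most
$5$, such that
\begin{equation}\label{5.3}
v_n^2F=2^{-n}F_n,\qquad (v_n')^2G=2^{-n}G_n .
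\end{equation}

{\bf Step 2:} {\em The series
\[
L=2\sum_{n\ge0}R_nM_{v_{n+1}}^2,\qquad L'=\sum_{n\ge0}R_n'M_{v_n'}^2
\]
converge in the weak operator topology, and}
\[
\|L\|\le600c_0^2\|\Lambda\|^2,\qquad\|L'\|\le300c_0^2\|\Lambda^{-1}\|^2 .
\]

By \eqref{5.1}, $R_nM_{v_{n+1}}^2=\alpha(v_{n+1})R_nM_{v_{n+1}}$. So for $x\in\cH$ and
$y\in\cN'$, Corollary \ref{C:row} gives
\begin{align*}
\sum_n|\langle R_nM_{v_{n+1}}^2x,y\rangle|
&\le\sup_n\|R_n\|\Big(\sum_n\|v_nx\|^2\Big)^{1/2}
\Big(\sum_n\|\alpha(v_n)^*y\|^2\Big)^{1/2}\\
&\le12c_0\|\Lambda\|\cdot5\|x\|\cdot5c_0\|\Lambda\|\|y\| .
\end{align*}
The second series is treated in the same way.

\medskip

{\bf Step 3:} {\em The restrictions of $L$ to $\cN$ and of $L'$ to $\cN'$ are
mutually inverse and implement $\Lambda$.}

\smallskip

Every term in the series for $L$ satisfies \eqref{5.1}, so $L$ does too. Likewise
$L'$ satisfies the corresponding relations for $\beta$. We now regard $L$ and $L'$ as
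operators between $\cN$ and $\cN'$. Since $\pi$ and $\pi'$ are surjective,
\[
La=\Lambda(a)L,\qquad L'\Lambda(a)=aL'\qquad(a\in\cA(\cN)).
\]
By \eqref{5.2} and \eqref{5.3},
\begin{align*}
LP_\cN F&=2\sum_{n\ge0}2^{-n-1}R_nF_{n+1}=\sum_{n\ge0}2^{-n}P_{\cN'}G_n=P_{\cN'}G,\\
L'P_{\cN'}G&=\sum_{n\ge0}2^{-n}R_n'G_n=\sum_{n\ge0}2^{-n}P_\cN F_n=P_\cN F .
\end{align*}
Thus $L'L$ commutes with $\cA(\cN)$ and fixes a cyclic vector. It follows that
$L'L=I$. In the same way $LL'=I$. The theorem holds with $C=600c_0^2$.
\end{proof}

Combining this with Theorem \ref{T:ball}, we get a statement about abstract tuples.

\begin{corollary}\label{C:tuples}
Let $\bT$ and $\bT'$ be pure commuting row contractions of defect one, possibly of
different lengths. Then every bounded algebra isomorphism from the commutant of
$\bT$ onto the commutant of $\bT'$ is implemented by a similarity.
\end{corollary}

\begin{example}
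The assumption on the defect cannot be dropped, even for one of the two tuples. Let
$2\le d<\infty$ and let $E_{ij}$, $0\le i,j\le d$, be the matrix units on
$\C^{d+1}$. The tuples $T_j=E_{j0}$ and $T_j'=d^{-1/2}E_{0j}$, $j=1,\dots,d$, are
pure commuting row contractions. Their defects are $1$ and $d$. Their commutants
are the linear spans of $I,T_1,\dots,T_d$ and of $I,T_1',\dots,T_d'$, and
transposition is an isometric isomorphism between these algebras. They are not
similar. Indeed, the ranges of the nilpotent elements span a space of dimension $d$
in the first algebra and of dimension $1$ in the second.
\end{example}

\section{Varieties and complete Pick spaces}\label{S:var}

Write $k_\zeta=k_d(\cdot,\zeta)$. For a nonempty set $X\subset\B^d$, let $\cN_X$ be
the closed span of $\{k_\zeta:\zeta\in X\}$. Restriction to $X$ is a unitary map from
the model space $\cN_X$ onto $\cH(X)$. By Theorem \ref{T:ball}(2) it carries
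$\cA(\cN_X)$ onto $\cM(X)$. We use these identifications without further comment.

\begin{proof}[Proof of Theorem \ref{T:B}]
An isomorphism $\Lambda$ between semisimple commutative Banach algebras is
automatically bounded. So Theorem \ref{T:A} gives an invertible operator
$L\colon\cH(\cV)\to\cH(\cV')$ such that $LM_\varphi=M_{\Lambda\varphi}L$.

Fix $\zeta\in\cV'$ and let $y=L^*k_\zeta$. This is a nonzero vector in $\cN_\cV$, and
\[
M_\varphi^*y=\overline{(\Lambda\varphi)(\zeta)}\,y\qquad(\varphi\in\cM(\cV)).
\]
Put $\lambda_j=(\Lambda z_j)(\zeta)$. Then
$\langle p,y\rangle=p(\lambda)\langle1,y\rangle$ for every polynomial $p$. Hence
$\langle1,y\rangle\ne0$ and
\[
\|y\|^2=|\langle1,y\rangle|^2\sum_{n\ge0}\Big(\sum_j|\lambda_j|^2\Big)^n .
\]
It follows that $\lambda\in\B^d$ and that $y$ is a nonzero multiple of $k_\lambda$.
Since $k_\lambda\in\cN_\cV$, every function in $\cH(k_d)$ which vanishes on $\cV$
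also vanishes at $\lambda$. Thus $\lambda\in\cV$.

We have obtained a map $\tau\colon\cV'\to\cV$ and a zero-free function $\omega$ with
$L^*k_\zeta=\overline{\omega(\zeta)}k_{\tau(\zeta)}$. Equivalently,
\[
Lf=\omega\cdot(f\circ\tau),\qquad\text{and hence}\qquad
\Lambda\varphi=\varphi\circ\tau .
\]
The same argument for $L^{-1}$ produces an inverse of $\tau$.

The middle kernel in \eqref{1.2} is $\langle LL^*k_\zeta,k_z\rangle$. So \eqref{1.2}
holds for some $c$, and (1) implies (4). Conversely, assume (4). Then $\omega$ is
zero-free, and $k_\zeta\mapsto\overline{\omega(\zeta)}k_{\tau(\zeta)}$ extends to an
operator which is bounded, is bounded below and has dense range. Its adjoint is the
invertible operator $f\mapsto\omega\cdot(f\circ\tau)$. Conjugation by this operator
carries $\cM(\cV)$ onto $\cM(\cV')$, so (3) holds. The implications
(3)$\Rightarrow$(2)$\Rightarrow$(1) are clear.
\end{proof}

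By a {\em complete Pick space} on a set $\Omega$ we mean a space with a kernel of the
form
\[
\frac{\delta(x)\overline{\delta(y)}}{1-\langle b(x),b(y)\rangle},
\]
where $\delta$ is zero-free and $b$ maps $\Omega$ into $\B^d$ for some $d\le\infty$.

\begin{corollary}\label{C:pick}
Two complete Pick spaces $\cH_1$ and $\cH_2$ on a set $\Omega$ have the same
multipliers if and only if $\cH_2=\omega\cH_1$, with equivalent norms, for some
zero-free function $\omega$ on $\Omega$.
\end{corollary}

\begin{proof}
Sufficiency is clear. Suppose that the multipliers are the same. By the closed graph
theorem the two multiplier norms are equivalent. The map
$f\mapsto\delta\cdot(f\circ b)$ identifies each space with a model space
$\cN_{b(\Omega)}$, and its multiplier algebra with $\cA(\cN_{b(\Omega)})$. So Theorem
\ref{T:A} gives an invertible $L\colon\cH_1\to\cH_2$ commuting with all
multiplications. Let $\delta_1$ be the function $\delta$ for $\cH_1$ and put
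$\omega=(L\delta_1)/\delta_1$. Then $Lf=\omega f$ for all $f=\varphi\delta_1$ with
$\varphi$ a multiplier, and by density for all $f\in\cH_1$. Since $L$ is onto and
$\cH_2$ has no common zero, $\omega$ is zero-free.
\end{proof}

For instance, a complete Pick space on $\D$ whose multiplier algebra is $H^\infty$
must be of the form $\omega H^2$.

\begin{remark}
In Theorem \ref{T:B} the coordinates of $\tau$ and $\tau^{-1}$ are multipliers. So the
necessary condition of \cite{DRS2} holds for all varieties. The examples in
\cite{DRS2,DHS} show that this condition is not sufficient, and \eqref{1.2} is the
exact strengthening required. Condition \eqref{1.2} involves all finite subsets of
$\cV'$. We do not claim that it reduces to a local geometric condition.
\end{remark}

\begin{remark}
The constant in Theorem \ref{T:A} does not depend on the spaces. Thus, for finite
subsets of the ball, the distortion of an isomorphism of multiplier algebras and the
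least distortion of a weighted composition operator inducing it control each other
polynomially, whatever the number of points and the dimension. These two ways of
comparing finite sets were studied in \cite{OPS}.
\end{remark}

The table below summarizes the classification of the algebras $\cM(\cV)$. The first
line is from \cite{DRS2}, for $d=d'<\infty$. The others are Theorem \ref{T:B}.
\[
\begin{array}{c|c}
\hline
\textbf{relation between }\cM(\cV)\textbf{ and }\cM(\cV')&\textbf{criterion}\\
\hline
\text{completely isometric isomorphism}&
\cV=\tau(\cV')\text{ for some }\tau\in\operatorname{Aut}(\B^d)\\
\text{similarity}&\text{equivalence of kernels \eqref{1.2}}\\
\text{completely bounded isomorphism}&\text{equivalence of kernels \eqref{1.2}}\\
\text{algebraic isomorphism}&\text{equivalence of kernels \eqref{1.2}}\\
\hline
\end{array}
\]

\end{document}
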